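\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\def\R{{\mathbb R}}
\def\H{{\mathbb H}}
\def\Re{\operatorname{Re}}
\def\Id{\mathrm{Id}}
\def\id{\mathrm{id}}
\def\dist{\operatorname{dist}}
\def\vol{\operatorname{vol}}
\def\ord{\operatorname{ord}}
\def\li{\operatorname{li}}
\def\ep{\epsilon}
\def\aa{{\cal A}}
\def\kk{{\cal K}}
\def\dd{{\cal D}}
\def\ff{{\cal F}}
\def\pp{{\cal P}}
\def\qed{\ \rule{6pt}{6pt}\bigskip}
\newcommand{\stat}[2]{\medskip\noindent{\bf #1.} {\it #2}\medskip}
\newcommand{\pf}[1]{\noindent{\it #1.}}

\begin{document}

\begin{center}
{\Large\bf Quarter pinching and the high frequency gap\\ of Ruelle zeta functions}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent
{\it Abstract.} For a closed negatively curved manifold, let $\sigma$ be the infimum of the abscissas to the right of which the Ruelle zeta function has finitely many zeros and poles, and let $h$ be the topological entropy. We prove that in every dimension the supremum of $\sigma/h$ over manifolds with curvature in $[-b^2,-1]$ equals $\min\{b/2,1\}$. So the zero-free strip given by Dolgopyat type estimates has no universal relative width, even at high frequency, and quarter pinching is the exact threshold. The prime geodesic theorem has no universal power saving either, however many secondary terms are allowed. The proof places an exactly affine horseshoe in the geodesic flow of a $C^\infty$ metric.

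\section{\sc Introduction}

Consider a closed orientable manifold $V$ of dimension $d+1\ge2$ with a $C^\infty$ metric $g$ of sectional curvature $K<0$. Let $h=h(g)$ be the topological entropy of the geodesic flow, and let
$$\zeta(s)=\prod_\gamma\bigl(1-e^{-s\ell(\gamma)}\bigr)^{-1}$$
be the {\it Ruelle zeta function}, the product being over primitive oriented closed geodesics. It converges for $\Re s>h$ and continues meromorphically to the plane \cite{GLP}, \cite{DZ}. Set
$$\sigma(g)=\inf\{\sigma:\ \zeta \mbox{ has finitely many zeros and poles in }\Re s>\sigma\}.$$
In constant curvature Selberg's theory gives $\sigma(g)=h/2$. In variable curvature, spectral estimates for Ruelle transfer operators give $\sigma(g)<h$, with no useful control on the difference. It is natural to ask whether $\sigma(g)\le h/2$ always holds, or at least whether $\sigma(g)\le\theta h$ for some $\theta<1$ depending only on the dimension. Both answers are negative, and the best bound can be found exactly.

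\stat{Theorem 1.1}{Let $d\ge1$ and $b>1$. Over all closed orientable $C^\infty$ Riemannian manifolds of dimension $d+1$ with $-b^2\le K\le-1$,
$$\sup\frac{\sigma(g)}{h(g)}=\min\Bigl\{\frac b2\,,\,1\Bigr\}.$$}

The inequality $\le$ follows directly from the work of Faure and Tsujii \cite{FT}, which extends \cite{Ts}. The new part is the reverse inequality. At the threshold $b=2$ it says the following.

\stat{Theorem 1.2}{For every $d\ge1$ and $\ep>0$ there is a closed orientable $C^\infty$ Riemannian manifold of dimension $d+1$ with $-4\le K\le-1$ whose zeta function has infinitely many zeros or poles in $\Re s>(1-\ep)h$. For $d=1$ they are poles.}

The question comes from the strong spectral estimates of Dolgopyat \cite{D}. Pollicott and Sharp \cite{PS} deduced from them, for surfaces, a zero-free strip for $\zeta$ and the asymptotic formula $\pi(T)=\li(e^{hT})+O(e^{cT})$ with $c<h$. Here $\pi(T)$ counts primitive closed geodesics of length at most $T$. Stoyanov \cite{St1} obtained the same conclusions for contact Anosov flows with Lipschitz stable holonomies, and Giulietti, Liverani and Pollicott \cite{GLP} for $1/9$-pinched metrics. The preprints \cite{St2} and \cite{Wu} treat general contact Anosov flows. What remains is the size of the gap. Square root cancellation predicts $\sigma=h/2$. This is conjectured for generic systems in \cite[Conjecture C.6]{FW}, following \cite{DP}, and its analogue for convex cocompact hyperbolic surfaces is conjectured in \cite{JN}.

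It is classical that small eigenvalues of the Laplacian produce finitely many poles close to $h$. These only add explicit terms to the formula for $\pi(T)$. The obstruction found here cannot be removed in this way. For complex $s$ write $\li(e^{sT})=\int_1^Te^{s\tau}\tau^{-1}d\tau$.

\stat{Corollary 1.3}{The manifold in Theorem 1.2 can be chosen so that no finite set of complex numbers $c_i,s_i$ satisfies
$$\pi(T)=\sum_ic_i\li(e^{s_iT})+O\bigl(e^{(1-\ep)hT}\bigr).$$}

Our manifolds depend on $\ep$ and our metrics are special. Nothing is claimed about generic or real-analytic metrics.

The examples contain a horseshoe whose return map is exactly affine, with a large integer multiplier $M$ and digits somewhat smaller than $\sqrt M$. The lengths of its closed orbits are almost in phase along a geometric sequence of frequencies. Cantor sets with such digits were used by Dyatlov and Jin \cite[Proposition 3.17]{DJ} to obtain small gains in the discrete fractal uncertainty principle; see also \cite{Ka}. The main task is to realize this model exactly in a Riemannian geodesic flow of almost constant curvature. The control of jets along one geodesic in Section 3.2 is in the spirit of Klingenberg and Takens \cite{KT}. We need this control along a Cantor set of geodesics at once.

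Section 2 collects the known facts that we use and introduces coordinates on hyperbolic space. In Section 3 we prescribe the scattering of a Cantor set of geodesics. Section 4 constructs the horseshoe and places it in a closed manifold of controlled entropy. In Section 5 we show that the other closed geodesics cannot cancel its contribution, and we prove the results above.

\section{\sc Preliminaries}

\subsection{\sc Resonances and sums over closed geodesics}

Closed geodesics are oriented and need not be primitive. We write $\ell$ for the length and $\ell^\#$ for the primitive length. Let ${\cal E}^k$, $0\le k\le 2d$, be the bundle of $k$-forms on the unit tangent bundle $SV$ that are annihilated by the geodesic vector field. We use three known results.

\smallskip
(A) \cite{GLP}, \cite{DZ}. The order of the pole of $\zeta$ at $s$ is $\ord(s)=\sum_k(-1)^{k+d}m_k(s)$, where $m_k(s)$ is the multiplicity of $s$ as a Pollicott--Ruelle resonance on ${\cal E}^k$. Zeros have negative order. If $d=1$ and $\Re s>0$, then $m_0(s)=m_2(s)=0$, so $\ord(s)\ge0$.

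\smallskip
(B) \cite[Section 1]{FT}. Let $\gamma_0^+$ be the exponential growth rate, in the uniform norm, of the pull-back by the flow on $|\det E^s|^{-1/2}\otimes{\cal E}^k$. For each $\ep>0$, only finitely many resonances on ${\cal E}^k$ satisfy $\Re s>\gamma_0^++\ep$.

\smallskip
(C) The local trace formula \cite{JZ}, \cite[Theorem 1.5 and Section 6]{JT}. For real $\sigma_1$ we have, as distributions in $\tau>0$,
$$\sum_\gamma\ell^\#(\gamma)\,\delta(\tau-\ell(\gamma))=\sum_{\Re s>\sigma_1}\ord(s)\,e^{s\tau}+F(\tau).$$
Here $F$ is supported in $[0,\infty)$, and its Laplace transform is holomorphic and polynomially bounded in $\Re s\ge\sigma_0$ for each $\sigma_0>\sigma_1$. This is the alternating sum of the formulas for the bundles ${\cal E}^k$. Adding a constant to the generator allows any value of $\sigma_1$.

\stat{Lemma 2.1}{If $-b^2\le K\le-1$, then $\sigma(g)\le\min\{b/2,1\}\,h(g)$.}

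\pf{Proof} Let $J_t$ be the unstable Jacobian of the time $t$ map. The flow has norm $O(J_t)$ on ${\cal E}^k$, and its stable Jacobian is comparable to $J_t^{-1}$. Since $J_t\le Ce^{dbt}$, we get $\gamma_0^+\le db/2$. Also $h\ge d$, because $h$ is the volume growth rate of the universal cover \cite{Ma}. Now apply (A) and (B). The bound $\sigma(g)\le h$ is trivial.\qed

Given $\eta\in(0,1/10)$, fix a function $\chi$ of Gevrey class $2$, supported in $[1-\eta,1+\eta]$ and equal to $1$ on $[1-\eta/2,1+\eta/2]$. Set
$$S_g(T,t)=\sum_\gamma\frac{\ell^\#(\gamma)}{\ell(\gamma)}\,\chi\bigl(\ell(\gamma)/T\bigr)\,e^{-it\ell(\gamma)}.$$
For an integer $j\ge2$, we say that $g$ {\it has property} $P(\sigma,j)$ if
$$|S_g(T,t)|\le t^je^{\sigma T}\quad\mbox{whenever } t\ge j \mbox{ and } 1\le T\le(\log t)^2.$$

\stat{Lemma 2.2}{Let $\sigma_0>0$. Suppose that $\sigma(g)<\sigma_0$, or else that $\sigma_0\ge h/2$ and $\pi(T)$ is a finite sum $\sum c_i\li(e^{s_iT})$ up to $O(e^{\sigma_0T})$. Then $g$ has property $P((1+\eta)\sigma_0,j)$ for some $j$.}

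\pf{Proof} In the first case take $\sigma(g)<\sigma_1<\sigma_0$ and test (C) against $\tau^{-1}\chi(\tau/T)e^{-it\tau}$. Laplace inversion on $\Re s=\sigma_0$ bounds the contribution of $F$ by $Ct^Ce^{(1+\eta)\sigma_0T}$. In the second case $\sum_{\ell\le T}\ell^\#/\ell=\pi(T)+O(e^{hT/2})$, and integration by parts gives the same bound for the error term. In both cases there remain finitely many terms
$$\int\chi(v)v^{-1}e^{(s_i-it)Tv}\,dv=O\bigl(e^{CT-c\sqrt{tT}}\bigr),$$
where we used the Gevrey condition. These are bounded for $1\le T\le(\log t)^2$.\qed

\subsection{\sc Coordinates on hyperbolic space}

Write points of $\H^{d+1}$ as $z=(x,y)\in\R^d\times(0,\infty)$. A unit vector at $z$ with forward endpoint $X\in\R^d$ has coordinates $(X,P,Z)$, where
$$P=\frac{x-X}{|x-X|^2+y^2},\qquad Z=\log\frac y{|x-X|^2+y^2}.$$
The pair $\xi=(X,P)$ labels the geodesic, whose backward endpoint is $X+P/|P|^2$. The flow is translation in $Z$, and the contact form is $\vartheta=dZ-2P\cdot dX$.

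Call a local diffeomorphism {\it admissible} if it preserves $\vartheta$ and has the form $(\xi,Z)\mapsto(\Psi\xi,Z+f(\xi))$. We denote it also by $\Psi$. Estimates for $\Psi-\id$ include $f$. Examples are
$$T_\alpha=(X+\alpha,P,Z),\qquad A_c=(cX,P/c,Z-\log c),\qquad U_\alpha=(X,P+\alpha,Z+2\alpha\cdot X).$$
The first two are induced by isometries. Let $\iota(z)=z/|z|^2$, and let $T^*_\alpha$ be the isometry $\iota T_\alpha\iota$.

\stat{Lemma 2.3}{There is an admissible map $E$, defined for $|X||P|<1$, such that $EA_c=A_cE$ and $ET^*_\alpha=U_\alpha E$ wherever both sides are defined. Moreover $E\xi=\xi+O(|\xi|^3)$, and the shift of $Z$ is $O(|\xi|^4)$.}

\pf{Proof} Let ${\sf s}$ be $\iota$ composed with reversal of vectors, and let ${\sf k}(X,P,Z)=(P,X,-Z+2X\cdot P)$. Both are involutions that reverse the flow and the sign of $\vartheta$, and both conjugate $A_c$ to $A_c^{-1}$. Also ${\sf s}T^*_\alpha{\sf s}=T_\alpha$ and ${\sf k}T_\alpha{\sf k}=U_\alpha$. Put $E={\sf ks}$. The $X$-component of ${\sf s}$ is
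$$\frac{P+|P|^2X}{1+2X\cdot P+|X|^2|P|^2}=P+O(|\xi|^3).$$
Since ${\sf s}^2=\id$, its $P$-component is $X+O(|\xi|^3)$. The shift of $Z$ under $E$ vanishes at $\xi=0$, and its differential is $O(|\xi|^3)$ because $E$ preserves $\vartheta$.\qed

\section{\sc Prescribing the scattering of geodesics}

\subsection{\sc Metrics on a slab}

Identify the slab $e^{-1}\le y\le1$ with $[0,1]\times\R^d$ by $(x,y)=(u,e^{-r})$. Consider the metrics
\begin{equation}\label{slab}
g_\varphi=(1+\varphi(r,u))^2dr^2+e^{2r}\langle Q(r)^{-1}du,du\rangle,
\end{equation}
where $Q=\Id$ and $\varphi=0$ near $r=0$ and $r=1$. The hyperbolic metric has $Q\equiv\Id$ and $\varphi\equiv0$. With $r$ as time, geodesics are the trajectories of the Hamiltonian
$$H=-(1+\varphi)\,\omega,\qquad \omega=\bigl(1-e^{-2r}\langle Qp,p\rangle\bigr)^{1/2}.$$
Fix a small $p_0>0$ and then a much smaller $\kappa>0$, both depending only on $d$. Assume that $\|Q-\Id\|_{C^2}\le\kappa$ and
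\begin{equation}\label{small}
|\partial_u^j\varphi|\le\kappa\qquad(j\le2).
\end{equation}
For $w=(w^0,w^1)$ with $|w|\le\kappa$, there is a unique geodesic $u=\gamma_w(r)$ from $(0,w^0)$ to $(1,w^1)$ with $|p|\le p_0$. Its length $D_\varphi(w)$ is smooth in $w$, and the first variation formula reads
\begin{equation}\label{var}
\frac d{ds}\Big|_{s=0}D_{\varphi+s\psi}(w)=\int_0^1\psi(r,\gamma_w(r))\,\omega\,dr.
\end{equation}
A hyperbolic geodesic $\xi$ near $0$ is given by $u=X+e^{-2r}P+O(|P|^3)$. So $\partial_w\gamma_w(r)$ is close to the linear map $(X+P,X+e^{-2}P)\mapsto X+e^{-2r}P$. Define the cone
$${\cal C}=\{(X+P,X+e^{-2}P):\ |X|\ge20|P|\ \mbox{ or }\ |P|\ge20|X|\}.$$
Then, for all $r$,
\begin{equation}\label{cone}
|\gamma_w(r)-\gamma_{w'}(r)|\le C|w-w'|,\qquad |\gamma_w(r)-\gamma_{w'}(r)|\ge c|w-w'|\ \mbox{ if }w-w'\in{\cal C}.
\end{equation}

An admissible map $\Psi$ that is $C^1$-close to the identity has a {\it generating function} $D_\Psi$. Given $w$, let $\xi$ be such that $\xi$ passes through $(0,w^0)$ and $\Psi\xi$ passes through $(1,w^1)$. Let $Z_0,Z_1$ be the values of $Z$ at these two points, and set $D_\Psi(w)=Z_1-Z_0-f(\xi)$. Preservation of $\vartheta$ gives $dD_\Psi=p^1\cdot dw^1-p^0\cdot dw^0$, where $p^0,p^1$ are the momenta at the two points. Thus the $1$-jet of $D_\Psi$ at $w$ determines $\xi$, $\Psi\xi$ and $f(\xi)$. Every function $C^2$-close to $D_\id$ arises in this way, and passing between $\Psi$ and $D_\Psi$ costs at most one derivative.

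Insert $g_\varphi$ into hyperbolic space. Comparing incoming and outgoing geodesics, together with their time parameters, defines its {\it scattering map}. This map is admissible and has generating function $D_\varphi$.

We now choose $Q$. For $\varphi=0$ the momentum $p$ is constant, and the variations of a geodesic are $v^0+\Pi_p(r)v^1$, where $\Pi_p(r)=\int_0^r\partial_p^2H\,dr$. Let $\pp_j(\R^k)$ denote the space of homogeneous polynomials of degree $j$.

\stat{Lemma 3.1}{There are $Q$, arbitrarily $C^2$-close to $\Id$ and with $\int_0^1e^{-2r}(Q-\Id)\,dr=0$, and disjoint closed intervals $I_3<I_4<\dots$ in $(0,1/2)$ with the following property. For $j\le N$ and $|p|\le p_0$, the polynomials
$$(v^0,v^1)\mapsto c\bigl(v^0+\Pi_p(r)v^1\bigr),\qquad r\in I_N,\ c\in\pp_j(\R^d),$$
span $\pp_j(\R^{2d})$.}

\pf{Proof} Take bump functions $\chi_i\ge0$ of integral $1$, supported in disjoint intervals that increase to $1/2$. Take symmetric matrices $S_i$ of norm $1$ that accumulate at every such matrix. Put $Q=\Id+\sum\ep_i\chi_iS_i$ on $[0,1/2]$. We let $\ep_i>0$ decrease so fast that $Q$ is smooth and close to $\Id$, and that $\sum_{i'>i}\ep_{i'}=o(\ep_i)$. One more small bump in $(1/2,1)$ gives the integral condition.

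Let $\Pi_p^0(r)$ correspond to $Q\equiv\Id$. It is analytic in $r$. In the gap just before the $i$th bump,
$$\Pi_p(r)=\Pi^0_p(r)+C_p-\Delta_i,\qquad\Delta_i=\ep_i\bigl(L_pS_i+o(1)\bigr).$$
Here $C_p$ and $\Delta_i$ do not depend on $r$, and $L_p$ is the derivative of $\partial_p^2H$ with respect to $Q$ at $Q=\Id$, $r=1/2$. The map $L_p=e^{-1}\Id+O(|p|^2)$ is invertible.

Suppose that a polynomial $F$ on symmetric matrices vanishes at $\Pi_p(r)$ for all $r\in(r_0,1/2)$. By analyticity, $F(\Pi_p^0(1/2)+C_p-\Delta_i)=0$ for large $i$. So the lowest homogeneous part of $F$ at $\Pi_p^0(1/2)+C_p$ vanishes at $-L_pS$ for every symmetric $S$. Hence $F=0$.

The polynomials in the statement include the $j$th powers of the linear forms with coefficients $(v,\Pi_p(r)v)$. A linear functional that annihilates these for $r\in(r_0,1/2)$ is given by a homogeneous polynomial $f$ with $f(v,\Pi_p(r)v)=0$. By the previous paragraph, $f(v,Sv)=0$ for all symmetric $S$, so $f=0$. By compactness in $p$, a closed subinterval of $(r_0,1/2)$ suffices for all $|p|\le p_0$ and $j\le N$. Choose the $I_N$ successively in this way.\qed

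Fix such a $Q$. The function $D_0$, which corresponds to $\varphi=0$, and the hyperbolic function $D_\id$ are even functions of $w^1-w^0$. They have the same value at $0$ and, by the integral condition, the same Hessian there. Together with Lemma 2.3 this gives
\begin{equation}\label{third}
D_0,\ D_\id,\ D_E\ \mbox{ and }\ D_{E^{-1}}\ \mbox{ have the same $3$-jet at } 0.
\end{equation}

\subsection{\sc Jets along one geodesic}

Lemma 3.1 and compactness give, for each $N$, a finite-dimensional space ${\cal V}_N\subset C_c^\infty(I_N)$ and a number $\kappa_N>0$ with the following property. Suppose that along $\gamma_w$ the bounds (\ref{small}) hold, and that they hold with $\kappa_N$ over $I_N$. Then for $j\le N$ the map
\begin{equation}\label{onto}
{\cal V}_N\otimes\pp_j(\R^d)\longrightarrow\pp_j(\R^{2d}),\qquad c\longmapsto\Bigl(v\mapsto\int_0^1 c\bigl(r;\partial_w\gamma_w(r)v\bigr)\,\omega\,dr\Bigr)
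\end{equation}
is onto, and its least-norm right inverse is bounded in terms of $N$. Indeed, over $I_N$ the variations of $\gamma_w$ are within $O(\kappa_N)$ of those in Lemma 3.1, after a uniformly invertible linear change of $v$.

Let $q(r,u)$ be a polynomial in $u$ of degree at most $N$, whose coefficients are smooth in $r$ and bounded by $B$. We call $(q,w)$ an {\it $(N,B)$-pair} if $|w|\le\kappa/2$ and $q$ agrees near $\gamma_w$ with a function $\varphi$ that satisfies (\ref{small}) with $\kappa/2$, and with $\kappa_N/2$ over $I_N$. Hamilton's equations involve no $r$-derivatives of $q$. Hence each derivative of $D_q$ at $w$ is bounded in terms of its order, $N$ and $B$.

\stat{Lemma 3.2}{For $N\ge3$ and $B\ge1$ there are $C,\ep>0$ with the following property. Let $(q,w)$ be an $(N,B)$-pair with geodesic $\gamma$. Let $f_j\in\pp_j(\R^{2d})$ satisfy $|f_j|\le e_j$, where $e_0=e_1=e_2\le\ep$ and $e_2\le e_3\le\dots\le e_N\le B$. Then there is a function
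$$\psi=\sum_{j\le2}c_j(r;u-\gamma(r))+\sum_{j=3}^Nc_j(r;u-\tilde\gamma(r)),\qquad c_j\in{\cal V}_N\otimes\pp_j(\R^d),\quad|c_j|\le Ce_j,$$
such that $\tilde\gamma$ is a geodesic of $g_{q+\psi}$ with ends $w$, $|\tilde\gamma-\gamma|\le Ce_2$, and
$$D_{q+\psi}(w+v)=D_q(w+v)+\sum_{j\le N}f_j(v)+O(|v|^{N+1}).$$
The function $\psi$ depends continuously on the data.}

\pf{Proof} The $2$-jet of the length at $w$ is a smooth function of $(c_0,c_1,c_2)$, with bounds depending only on $N$ and $B$. By (\ref{var}), its derivative at $0$ is block triangular, with diagonal blocks (\ref{onto}). The inverse function theorem, applied on the range of the right inverse, gives $c_0,c_1,c_2=O(e_2)$ that produce the required $2$-jet. Let $\tilde\gamma$ be the new geodesic.

For $j\ge3$, adding a multiple of $c_j(r;u-\tilde\gamma)$ changes neither $\tilde\gamma$ nor its linearized equation. By (\ref{var}), adding $c_j(r;u-\tilde\gamma)$ therefore leaves the $(j-1)$-jet of the length unchanged, and changes the term of degree $j$ by exactly (\ref{onto}). The higher terms change by $O(|c_j|)$. Solve for $c_3,\dots,c_N$ in turn. At degree $j$ the discrepancy is $O(e_j+\sum_{i<j}|c_i|)=O(e_j)$.\qed

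\subsection{\sc A Cantor set of geodesics}

\stat{Proposition 3.3}{Fix $\eta\in(0,1/10)$ and $B\ge1$, and let $M$ be sufficiently large. Let $0<\rho_0\le M^{-1/4}$ and $\rho_l=\rho_0M^{-l}$. Let $\kk\subset\{|w|\le\rho_0\}$ be a compact set such that:

{\rm(a)} $\kk$ has nested finite partitions $\dd_l$, $l\ge1$, into compact sets of diameter at most $\rho_l$, and distinct members of $\dd_l$ are at distance at least $M^\eta\rho_l$;

{\rm(b)} $w-w'\in{\cal C}$ for all $w,w'\in\kk$.

\noindent
Let $D_*$ be a $C^\infty$ function on $\{|w|\le2\rho_0\}$ with $\|D_*\|_{C^{14}}\le B$. Assume that the $2$-jet of $D_*-D_0$ at $0$ has norm at most $\rho_0^4$. Then there is a $C^\infty$-continuous family of functions $\varphi^\mu\in C^\infty$, $|\mu|\le\rho_0^4$, supported in $\{|u|\le3M^{\eta/2}\rho_0\}$, such that $D_{\varphi^\mu}$ and $D_*+\mu$ have the same $1$-jet at every point of $\kk$. Moreover $\|\varphi^\mu\|_{C^2}\to0$ as $M\to\infty$, uniformly in the data.}

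\pf{Proof} Put $\delta_l=M^{\eta/2}\rho_l$, $\dd_0=\{\kk\}$ and $w_\kk=0$. For every other piece $\Delta$ choose $w_\Delta\in\Delta$. We construct functions $\varphi_l$ and integers $N_l\to\infty$, with $N_0=13$ and $N_{l+1}-N_l\in\{0,1\}$. Write $N=N_l$, and for $\Delta\in\dd_l$ let $\gamma_\Delta$ be the geodesic of $g_{\varphi_l}$ with ends $w_\Delta$. We require:

\smallskip
(i) $\varphi_l$ is supported over $I_{13}\cup\dots\cup I_N$. It satisfies (\ref{small}) with $\kappa/2$, and with $\kappa_N/2$ over $I_N$.

(ii) On the tube $|u-\gamma_\Delta|\le\delta_l$, $\varphi_l$ is a polynomial $q_\Delta$ in $u$ of degree at most $N$. Its coefficients are bounded by a constant $B_N$ that does not depend on $l$.

(iii) The $N$-jet of $D_{\varphi_l}-D_*-\mu$ at $w_\Delta$ is zero.

\smallskip
\noindent
Let $\chi_0$ be a cutoff equal to $1$ on the unit ball of $\R^d$ and supported in the ball of radius $2$.

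\smallskip
{\it Level zero.} Apply Lemma 3.2 with $q=0$, $w=0$, $N=13$, $e_2=O(\rho_0^4)$ and $e_j=O(1)$ for $j\ge3$. Put $\varphi_0=\chi_0((u-\tilde\gamma)/\delta_0)\,\psi$. Then $\|\varphi_0\|_{C^2}=O(\rho_0^4\delta_0^{-2}+\delta_0)=o(1)$. The coefficients of $\psi$ are bounded independently of $M$.

\smallskip
{\it From $l$ to $l+1$.} Let $\Delta'\in\dd_{l+1}$ lie in $\Delta\in\dd_l$. By (\ref{cone}), the geodesics with ends on the segment $[w_\Delta,w_{\Delta'}]$ lie well inside the tube in (ii). So (iii) and Taylor's formula give
$$|\partial^j(D_{\varphi_l}-D_*-\mu)(w_{\Delta'})|\le C\rho_l^{N+1-j}\qquad(j\le N+1).$$
The constant depends only on $N$, $B_N$ and $\|D_*\|_{C^{N+1}}$. Apply Lemma 3.2 of order $N_{l+1}$ to $(q_\Delta,w_{\Delta'})$, with $e_j=C\rho_l^{N+1-\max(j,2)}$, so as to remove this jet. Then add $\chi_0((u-\tilde\gamma)/\delta_{l+1})\,\psi$ to $\varphi_l$. Doing so for all $\Delta'$ defines $\varphi_{l+1}$.

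Each geodesic moves by $O(\rho_l^{N-1})$, which is much less than $\rho_{l+1}$. By (a), (b) and (\ref{cone}), the supports of the added functions are disjoint, and each lies in the tube of its parent. Hence (ii), apart from the bound on the coefficients, and (iii) hold at level $l+1$. Let $\Gamma_k$ bound the $C^k$ norms of the curves $\gamma,\tilde\gamma$ used in this step. On the support of an added function we have $\psi=O(\rho_l^{N-1})$, and each derivative costs at most a factor $\rho_{l+1}^{-1}$. Thus
\begin{equation}\label{step}
\|\varphi_{l+1}-\varphi_l\|_{C^k}\le C_{N,k}(1+\Gamma_k)^k\rho_l^{N-1-k}M^k,
\end{equation}
with $C_{N,k}$ independent of $l$. The number $\Gamma_2$ is bounded by an absolute constant. The polynomial coefficients change by $O(\rho_l)$ if $N_{l+1}=N_l$, and by $O(1)$ if the order is raised.

\smallskip
{\it Choice of the orders.} While $N_l=13$, all constants are independent of $M$. For $k=2$ the bound (\ref{step}) is then $O(\rho_l^{10}M^2)=O(\rho_lM^{-1/4})$. For large $M$ the construction can therefore continue at order $13$ indefinitely, with total $C^2$ change $o(1)$.

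Suppose that it can continue indefinitely at order $N-1$. Raising the order to $N$ changes the coefficients by an amount bounded independently of the level at which this is done. So $B_N$ can be fixed first, and with it all the constants for steps of order $N$. We then raise the order at a level so deep that three conditions hold. First, Lemma 3.2 and the tube inclusions apply at all later steps of order $N$. Second, the later changes respect the bound $B_N$. Third, every step with $N_{l+1}=N$ satisfies
\begin{equation}\label{sum}
\|\varphi_{l+1}-\varphi_l\|_{C^k}\le(1+\Gamma_k)^k\rho_l\qquad(k\le N-4),
\end{equation}
which is possible by (\ref{step}). No earlier correction was made over $I_N$, so (i) also holds if the level is deep enough. This completes the induction.

\smallskip
{\it Convergence.} By Hamilton's equations, $\Gamma_k$ is bounded in terms of the $C^{k-1}$ norms of $\varphi_l$ and $\varphi_{l+1}$. So (\ref{sum}) and induction on $k$ show that $\varphi_l$ converges in every $C^k$. Call the limit $\varphi^\mu$. Every point of $\kk$ is within $\rho_l$ of a point $w_\Delta$ with $\Delta\in\dd_l$, so (iii) gives the equality of $1$-jets on $\kk$. The integers $N_l$ can be chosen independently of $\mu$. Each step is continuous in $\mu$, and the convergence is uniform in $\mu$.\qed

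\section{\sc An affine horseshoe in a closed manifold}

\subsection{\sc The horseshoe}

Fix $\eta\in(0,1/10)$. For a large integer $M$ put
$$\theta=M^{-\eta},\qquad\beta=M^{-1/2+\eta},\qquad m=\lfloor M^{1/2-2\eta}\rfloor,\qquad\aa=\{1,\dots,m\}^d.$$
For $a\in\aa$ let $\alpha_a=\beta a$, so that $|\alpha_a|=O(\theta)$. Let $B_a^+$ be the half-ball of Euclidean radius $M^{-1/2}$ centred at $(\alpha_a,0)$, and let $B_a^-=\iota B_a^+$. These half-balls are pairwise disjoint. The isometry
$$G_a=T^*_{\alpha_a}A_MT_{-\alpha_a}$$
maps $B_a^+$ onto the closed exterior of $B_a^-$. So the $G_a$ generate a Schottky group $\Gamma$, and the complement $\ff$ of the half-balls is a fundamental domain. Put $Y=\Gamma\backslash\H^{d+1}$.

Two bounding hemispheres of the same sign, with labels $a\ne a'$, are at distance $2\log(M^\eta|a-a'|)+O(1)$. Two of opposite sign are at distance at least $\log M-O(1)$. Fix one hemisphere and sum $e^{-(d/2)\dist}$ over the others. The result is
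$$O\bigl(M^{-\eta d}\log M+m^dM^{-d/2}\bigr)<1.$$
The geodesic from $o\in\ff$ to $Go$ crosses copies of $\ff$ from one hemisphere to another, as prescribed by the reduced word $G$. Summing over reduced words gives
\begin{equation}\label{poinc}
\sum_{G\in\Gamma}e^{-(d/2)\dist(o,Go)}<\infty.
\end{equation}
The free homotopy classes of the words $G_{a_n}\cdots G_{a_1}$ and of their inverses will be called {\it horseshoe classes of period $n$}.

\stat{Theorem 4.1}{Let $\ep>0$ and let $M$ be sufficiently large. There is a $C^\infty$-continuous family of metrics $g_\mu$ on $Y$, $|\mu|\le M^{-2}$, that are $\ep$-close to the hyperbolic metric in $C^2$ and equal to it outside a fixed compact set. There are also compact flow-invariant sets $\Lambda_\mu$ of unit vectors, symmetric under reversal and depending continuously on $\mu$, such that:

{\rm(a)} The closed geodesics in the horseshoe classes are orbits in $\Lambda_\mu$. With indices taken modulo $n$, their lengths are
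\begin{equation}\label{length}
\ell_\mu(a_1,\dots,a_n)=n(\log M+\mu)-2\beta^2\sum_{i=1}^n\sum_{e\ge1}\langle a_i,a_{i+e}\rangle M^{1-e}.
\end{equation}

{\rm(b)} Every complete $g_0$-geodesic that lies in the projection of $\Lambda_0$ to $Y$ is an orbit in $\Lambda_0$.}

\pf{Proof} The model return maps are the affine maps $L_a=U_{\alpha_a}A_MT_{-\alpha_a}$. Set
$$\Sigma=\Bigl\{\sum_{j\ge0}\alpha_{a_j}M^{-j}:\ a_j\in\aa\Bigr\},\qquad\Sigma_a=\alpha_a+M^{-1}\Sigma.$$
In the variables $(X,P)$, the map $L_a$ takes $\Sigma_a\times\Sigma$ onto $\Sigma\times\Sigma_a$. By Lemma 2.3,
\begin{equation}\label{Ga}
G_a=E^{-1}U_{\alpha_a}A_M\,E\,T_{-\alpha_a}.
\end{equation}
We remove the two nonlinear factors by changing the metric in the slabs
$$e^{-1}\le y\le1\qquad\mbox{and}\qquad e^{-1}M^{-1/4}\le y\le M^{-1/4}.$$
The isometry $A_{M^{1/4}}$ identifies the lower slab with the upper one. In each slab we use a metric (\ref{slab}) over $|x|\le1$, and pass to the hyperbolic metric by a cutoff over $1\le|x|\le2$. These regions lie in the interior of $\ff$. The matrix $Q$ is fixed first, as close to $\Id$ as $\ep$ requires.

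\smallskip
{\it The upper slab.} Let $N$ be a large integer, depending only on $\eta$. By (\ref{third}) and Lemma 3.2 with $e_2=0$, there is a polynomial $\psi=O(|u|^3)$ such that $D_\psi$ and $D_E$ have the same $N$-jet at $0$. Cutting $\psi$ off near $u=0$ makes it as small as we wish in $C^2$. The scattering map $J$ of the resulting metric does not depend on $M$, and
$$R:=EJ^{-1}=\id+O(|\xi|^N).$$
Cut off $D_R-D_\id$ at scale $\theta$. This gives a globally defined admissible map $\tilde R$, equal to $R$ near $\Sigma\times\Sigma$, with $\|\tilde R-\id\|_{C^{15}}=O(\theta^{N-16})$.

\smallskip
{\it The lower slab.} On $\Sigma_a\times\Sigma$ we want its scattering map to be $W_a=G_a^{-1}J^{-1}L_a$, followed by the shift $Z\mapsto Z-\mu$. Use the coordinates $\tilde\xi=A_{M^{1/4}}T_{-\alpha_a}\xi$. By (\ref{Ga}), and since $E$ commutes with dilations, $W_a$ agrees on this set with
$$W=E^{-1}\,\Upsilon^{-1}\tilde R\,\Upsilon,\qquad\Upsilon=U_{\alpha_a}A_{M^{3/4}}.$$
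We have $\|\Upsilon^{-1}\tilde R\Upsilon-\id\|_{C^{15}}=O(M^{20}\theta^{N-16})$. Choose $N$ so that this is $O(M^{-3})$. Put $D_*=D_W$ and $\rho_0=C\theta M^{-1/4}$, with $C$ a large constant. Then $M^{-2}\le\rho_0^4$. By (\ref{third}), $D_*$ satisfies the hypotheses of Proposition 3.3, with $B$ independent of $M$ and $a$.

In the new coordinates, $\Sigma_a\times\Sigma$ becomes $M^{-3/4}\Sigma\times M^{-1/4}\Sigma$. Let $\kk$ be the corresponding set of ends $w$. The map $\tilde\xi\mapsto w$ has differential $(X+P,X+e^{-2}P)+o(1)$ on the relevant ball.

The cylinders of depth $l\ge1$ in $\Sigma$ have diameter $O(\theta M^{-l})$, and their mutual distances are at least $\beta M^{1-l}/2$. So products of two such cylinders give pieces of $\kk$ of diameter at most $\rho_l$, at mutual distance at least $cM^{2\eta}\rho_l$. This is condition (a) of Proposition 3.3. Next, nonzero differences of the two coordinates have norms in the sets
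$$\bigcup_{j\ge0}M^{-j}\bigl[\tfrac12M^{-5/4+\eta},\,CM^{-3/4-\eta}\bigr]\quad\mbox{and}\quad\bigcup_{j\ge0}M^{-j}\bigl[\tfrac12M^{-3/4+\eta},\,CM^{-1/4-\eta}\bigr]$$
respectively. A number in one set differs from any number in the other by a factor of at least $cM^{2\eta}$. This gives condition (b).

Proposition 3.3 now provides a perturbation for each $a$. In the rescaled slab their supports have radius $O(M^{-1/4-\eta/2})$, and their centres are at least $M^{-1/4+\eta}$ apart. So the supports are disjoint. This defines $g_\mu$.

\smallskip
{\it The orbits.} Let a geodesic leave the upper slab as $\xi\in\Sigma_a\times\Sigma$. It crosses the lower slab and emerges as $W_a\xi$. The forward endpoint of $W_a\xi$ is within $O(\theta/M)$ of $\alpha_a$, and its backward endpoint has norm at least $c/\theta$. So it leaves $\ff$ through $\partial B_a^+$. It re-enters through $\partial B_a^-$ as $G_aW_a\xi=J^{-1}L_a\xi$. This geodesic has $|X|+|P|=O(\theta)$, so it meets $|z|\le3$ only while descending. On the way it meets no other half-ball: its endpoints lie outside the other $B^-_{a'}$, and the $B^+_{a'}$ lie below the slabs. It crosses the upper slab and emerges as $L_a\xi$.

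Thus the return map on $\Sigma\times\Sigma$ is exactly the affine one. Let $\Lambda_\mu$ consist of these orbits and their reverses. For a periodic sequence $(a_i)$ the periodic points have $X_i=\sum_{e\ge0}\alpha_{a_{i+e}}M^{-e}$. The $i$th return shifts $Z$ by $-\log M-\mu+2\alpha_{a_i}\cdot X_{i+1}$. The length of the closed orbit is minus the sum of these shifts, which is (\ref{length}). Closed geodesics are unique in their free homotopy classes, so (a) follows.

By (\ref{cone}), the projection of $\Lambda_0$ meets the lower slab, over $|x|\le1$, in disjoint arcs indexed by a Cantor set. A geodesic contained in the projection that meets the interior of one of these arcs must follow it. It is then an orbit in $\Lambda_0$. Now remove the interiors of the arcs. What remains in $\ff$ is an upper part, which touches only the hemispheres $\partial B^-_a$, and disjoint lower parts, each of which touches a single $\partial B_a^+$. The components of the lift of this set to $\H^{d+1}$ are bounded, so they contain no complete geodesic. This proves (b).\qed

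\subsection{\sc Closing the manifold}

Let $Y_0\subset Y$ be a smooth compact convex core whose interior contains the perturbations and the projections of the sets $\Lambda_\mu$. In the next statement the constants in $O(\ep)$ depend only on $d$. The warping in the proof is a standard device; compare \cite{FJ}.

\stat{Proposition 4.2}{Let $1<b\le2$ and let $\ep$ be small. The metrics $g_\mu$ on $Y_0$ have a common extension to a closed orientable manifold $V\supset Y_0$, with
$$-1-O(\ep)\le K\le-b^{-2}+O(\ep),\qquad h(g_0)\le d/b+O(\ep).$$}

\pf{Proof} Take a closed orientable hyperbolic manifold $V_0$ of dimension $d+1$ whose geometrically finite subgroups are separable. Such manifolds exist by \cite{Sc} for $d=1$ and by \cite{BHW} for $d\ge2$. The pairs of fixed points of elements of $\pi_1V_0$ are dense. So high powers of suitable elements generate a Schottky group $\Gamma'$ whose half-balls lie in the $B_a^\pm$ and are paired in the same way. The quotient $Y'=\Gamma'\backslash\H^{d+1}$ is diffeomorphic to $Y$, preserving orientation. By separability, every compact subset of $Y'$ embeds in a finite cover of $V_0$. Rescale $V_0$ and $Y'$ to curvature $-b^{-2}$.

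In normal coordinates on $\partial Y_0\times[0,\infty)$, the ends of $Y$ and $Y'$ have the metrics
$$dr^2+e^{2r}\bigl(k+O(e^{-2r})\bigr)\qquad\mbox{and}\qquad dr^2+e^{2r/b}\bigl(k'+O(e^{-2r/b})\bigr).$$
Here $k,k'$ are metrics on $\partial Y_0$, and the errors are estimated with all derivatives. Starting at a very large $r$, join them by a metric $dr^2+e^{2v(r)}k_r$ with $1/b\le v'\le1$ and $|v''|\le\ep$. We let $k_r$ move so slowly from $k$ to $k'$ that its first two $r$-derivatives are $O(\ep)$. The second end is attached with radial variable $bv(r)$. Since $v$ is very large, the intrinsic curvature of the level sets is negligible. So all sectional curvatures in the joining region equal $-v'^2+O(\ep)$.

We obtain a complete manifold $\hat Y\supset Y_0$. Outside a compact convex set $Y_1$ it is isometric to a neighbourhood of infinity in $Y'$. Replace the corresponding compact part of $Y'$, embedded in finite covers of $V_0$, by $Y_1$. This gives closed orientable manifolds $V_j$ that contain larger and larger neighbourhoods of $Y_1$ in $\hat Y$. They have curvature $-b^{-2}$ outside $Y_1$.

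It remains to bound the entropy. Put $s=d/b+C\ep$. By (\ref{poinc}), the convexity of $Y_0$ and the inequality $d/2\le d/b$, the Poincar\'e series of $\Gamma$ on the universal cover of $(\hat Y,g_0)$ converges at $s$. Let $\bar z$ denote the nearest point to $z$ in the lift $\tilde Y_1$ of $Y_1$, and fix $o\in\tilde Y_1$. Negative curvature gives $\dist(o,z)\ge\dist(o,\bar z)+\dist(\bar z,z)-C$. The $r$-neighbourhood of $Y_1$ has volume $O(e^{dr/b})$. Hence
$$\vol B(o,R)\le C\sum_{\dist(o,Go)\le R+C}e^{(d/b)(R-\dist(o,Go))}\le Ce^{sR}.$$
The same bound holds for every centre $z$. Indeed, the points $z'\in B(z,R)$ for which $[z,z']$ avoids $\tilde Y_1$ have volume $O(e^{dR/b})$, by polar coordinates. The other points lie in $B(\bar z,R)$, and $\bar z$ is at bounded distance from $\Gamma o$.

For fixed $R$ and large $j$, every ball of radius $R+3$ in the universal cover of $V_j$ is isometric to a ball of constant curvature $-b^{-2}$ or to a ball in the universal cover of $\hat Y$. So its volume is at most $Ce^{sR}$, with $C$ independent of $R$ and $j$. Take a maximal $1$-separated set. Each ball of radius $R+2$ contains at most $Ce^{sR}$ of its points. Counting chains of such points bounds the volume of a ball of radius $nR$ by $C'(Ce^{sR})^n$. By \cite{Ma}, $h\le s+R^{-1}\log C$. Take $R$ large, and then $j$ large.\qed

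\section{\sc Zeros and poles at high frequency}

We first show that the horseshoe terms add up with little cancellation. The following lemma is proved by a familiar induction from the theory of partition functions; see \cite{Ba}.

\stat{Lemma 5.1}{Let $\Phi(a)=\sum_i\phi_i(a_i)+\sum_{\{i,j\}}\phi_{ij}(a_i,a_j)$ be a real function on $\aa^n$, the second sum being over pairs of distinct indices. Suppose that $\|\phi_i\|_\infty+\sum_{j\ne i}\|\phi_{ij}\|_\infty\le1/20$ for all $i$. Then
$$\Bigl|\sum_{a\in\aa^n}e^{\mathrm i\Phi(a)}\Bigr|\ge\bigl(\tfrac34|\aa|\bigr)^n.$$}

\pf{Proof} Let $\Xi_{i,x}$ be the part of the sum with $a_i=x$. We show by induction on $n$ that $\Xi_{i,x}\neq0$ and $|\Xi_{i,x}/\Xi_{i,x'}-1|\le1/4$ for all $i,x,x'$. This implies that the modulus of the full sum is at least $\frac34|\aa|\,|\Xi_{i,x}|$, and the lemma follows by iteration.

The case $n=1$ is clear. In general, $e^{-\mathrm i\phi_i(x)}\Xi_{i,x}$ is a sum of the same type in $n-1$ variables, with one-variable terms $\phi_j+\phi_{ij}(x,\cdot)$. In particular it is nonzero. Change $x$ to $x'$ in these terms, one index $j$ at a time. All the intermediate sums satisfy the hypothesis. By the inductive assumption, the change at $j$ multiplies the sum by a number within
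$$2\|\phi_{ij}\|_\infty\cdot\frac{5/4}{3/4}\le4\|\phi_{ij}\|_\infty$$
of $1$. Hence $|\Xi_{i,x}/\Xi_{i,x'}-1|\le e^{1/5}-1<1/4$.\qed

Put $t_k=\pi M^{k-1}/\beta^2$. In $t_k\ell_0(a)$, the terms of (\ref{length}) with $e\le k$ are multiples of $2\pi$. The remaining terms that involve a given index $i$ have total size at most $4\pi dm^2/(M-1)=O(M^{-4\eta})$. For large $M$, Lemma 5.1 therefore gives, for all $n$ and $k$,
\begin{equation}\label{lower}
\Bigl|\sum_{a\in\aa^n}e^{-it_k\ell_0(a)}\Bigr|\ge M^{\sigma_*n},\qquad\sigma_*=\frac{\log(3m^d/4)}{\log M}=d\bigl(\tfrac12-2\eta\bigr)+o(1).
\end{equation}

Next we perturb the metric on $V$ so as to move all the other lengths.

\stat{Lemma 5.2}{There are a smooth function $\psi\ge0$ on $V$, a constant $c>0$ and a closed square $\Omega$ centred at $0\in\R^2$ such that the metrics $g_{\lambda,\mu}=e^{2\lambda\psi}g_\mu$, $(\lambda,\mu)\in\Omega$, have the following properties. The lengths of the horseshoe classes are given by {\rm(\ref{length})}. The length of every other class satisfies $\partial_\lambda\ell\ge c$ and $|\partial_\lambda^i\ell|\le C_i\,\ell$ for $i\ge1$, with constants independent of the class and of $(\lambda,\mu)$.}

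\pf{Proof} We claim that the projection of $\Lambda_0$ has a neighbourhood $U$ such that, for all metrics $C^1$-close to $g_0$, every closed geodesic contained in $U$ lies in a horseshoe class. Suppose not, and take counterexamples for shrinking neighbourhoods. By Theorem 4.1(b), their tangent vectors approach $\Lambda_0$ uniformly. The forward and reversed parts of $\Lambda_0$ are disjoint compact sets, so each counterexample eventually stays close to one of them. It then always leaves $\ff$ through hemispheres of the same sign. So it lies in a horseshoe class, a contradiction.

Let $\psi$ vanish near the projection of $\Lambda_0$ and equal $1$ outside a compact subset of $U$. For small $\Omega$, the orbits in $\Lambda_\mu$ are unaffected. Every other closed geodesic leaves $U$, so $\partial_\lambda\ell=\int\psi\,ds\ge c$.

Finally, write nearby closed curves as normal graphs over a given closed geodesic. The linearized geodesic equation is the Jacobi operator. By the maximum principle, its inverse is bounded in the uniform norm, independently of the geodesic. The implicit function theorem then bounds the $\lambda$-derivatives of the graph uniformly. Integrating the length element gives the bounds on $\partial^i_\lambda\ell$.\qed

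\stat{Proposition 5.3}{Let $\sigma<\sigma_*$. For a residual set of $(\lambda,\mu)\in\Omega$, the metric $g_{\lambda,\mu}$ has none of the properties $P(\sigma,j)$.}

\pf{Proof} For each $j$, the set of parameters with property $P(\sigma,j)$ is closed, since $S_g(T,t)$ is continuous in $g$. By Baire's theorem it suffices to show that this set contains no open rectangle. Suppose that it does. Choose smooth functions $\chi_1(\lambda),\chi_2(\mu)\ge0$ of integral $1$ whose product is supported in the rectangle. Fix an integer $A>j/(\sigma_*-\sigma)$. For large $k$ put
$$t=t_k,\qquad n=Ak,\qquad T=n\log M,\qquad {\cal I}=\iint S_{g_{\lambda,\mu}}(T,t)\,e^{itn\mu}\chi_1(\lambda)\chi_2(\mu)\,d\lambda\,d\mu.$$
Then $T=A\log t+O(1)$, so $P(\sigma,j)$ gives $|{\cal I}|\le Ce^{(\sigma+j/A)T}$.

At most $e^{CT}=O(t^{CA})$ classes contribute to ${\cal I}$. They are of three kinds.

For a class that is not a horseshoe class, integrate by parts in $\lambda$. By Lemma 5.2, its contribution is $O_L(T^{C_L}t^{-L})$ for every $L$.

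For a horseshoe class of period $n'\ne n$, the length is $\ell_0(a)+n'\mu$, with $n'=O(T)$. The phase in $\mu$ is $t(n-n')\mu$. Integration by parts in $\mu$ gives the same bound. Taking $L$ large, these two kinds contribute $o(1)$ in total.

For a horseshoe class of period $n$, we have $\ell/T=1+O(\theta^2)$, so the cutoff $\chi$ equals $1$. A cyclic word arises from $n\ell^\#/\ell$ elements of $\aa^n$, and it occurs with two orientations. Hence
$${\cal I}=\frac2n\sum_{a\in\aa^n}e^{-it\ell_0(a)}+o(1).$$
By (\ref{lower}), $|{\cal I}|\ge e^{\sigma_*T}/n$ for large $k$. This contradicts $\sigma+j/A<\sigma_*$.\qed

\pf{Proof of Theorem {\rm1.1}} The upper bound is Lemma 2.1. For the lower bound, take $1<b'<\min\{b,2\}$ and small $\ep,\eta>0$. Apply Theorem 4.1, and then Proposition 4.2 with $b'$ in place of $b$. Apply Proposition 5.3 with $\sigma=\sigma_*-\eta$, and choose $g=g_{\lambda,\mu}$ in the residual set with $(\lambda,\mu)$ very close to $0$. The curvature and entropy bounds of Proposition 4.2 persist for $g$. By Lemma 2.2,
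$$\sigma(g)\ge\sigma_0:=\frac{\sigma_*-\eta}{1+\eta}=\frac d2-O(\eta),\qquad\mbox{while}\qquad h(g)\le\frac d{b'}+O(\ep).$$
Since $b'<b$, for small $\ep$ a constant multiple of $g$ has curvature in $[-b^2,-1]$. The ratio $\sigma(g)/h(g)$ is scale invariant and is at least $b'/2-O(\ep+\eta)$. Let $\ep,\eta\to0$ and $b'\to\min\{b,2\}$.\qed

\pf{Proof of Theorem {\rm1.2} and Corollary {\rm1.3}} We may assume that the given $\ep$ is less than $1/2$. In the preceding proof take $b=2$, and choose $b'$ and the small parameters so that $\sigma_0>(1-\ep)h(g)$. Then $\zeta$ has infinitely many zeros or poles in $\Re s>(1-\ep)h$. By (A), they are poles when $d=1$.

Since $\sigma_0>h/2$, an expansion of $\pi(T)$ as in Corollary 1.3 would, by Lemma 2.2, give property $P(\sigma_*-\eta,j)$ for some $j$. This is excluded by the choice of $g$. Both conclusions are unaffected by rescaling the metric.\qed

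\end{document}
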